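\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Robust local-to-global rigidity of Bruhat-Tits buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the Bruhat-Tits building of $\PGL(d,K)$, where $K$ is a finite extension of $\Q_p$ and $d$ exceeds an absolute constant. We prove that there are $R$ and $C$ such that a finite graph in which all but $b$ of the balls of radius $R$ are those of $X$ is, up to $Cb$ vertices, a disjoint union of quotients of $X$ by cocompact lattices. The graph is not assumed to carry any labelling or group action. In particular, every Benjamini-Schramm approximation of $X$ is essentially arithmetic.
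\end{abstract}

\maketitle

Following Benjamini and Georgakopoulos, one says that a vertex-transitive graph is local-to-global rigid (LG-rigid) when, for some $R$, it covers every connected graph with the same balls of radius $R$; see \cite{BE,G,ST19}. De la Salle and Tessera \cite{ST16} proved that for $d\geq 4$, the $1$-skeleton $X_d(K)$ of the building of $\PGL(d,K)$ has this property exactly when the non-archimedean local field $K$ has characteristic $0$. Escalier \cite{Es} extended their rigidity result to torsion-free lattices.

These theorems say nothing about a graph with a single wrong ball. In the theory of graph limits and in property testing, however, one only knows that \emph{most} balls are right. A result in this direction, suggested by Benjamini, appears in \cite{ST19}. It assumes that the graphs are asymptotically simply connected, which cannot be read off balls of a fixed radius. Here we assume nothing beyond the count of wrong balls.

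Call a vertex of a graph \emph{$R$-bad} if the rooted ball of radius $R$ around it is not isomorphic to that of $X$. We say that $X$ is \emph{robustly LG-rigid} if there are $R$ and $C$ with the following property. For every finite graph $Y$ with $b$ vertices that are $R$-bad, there are cocompact lattices $\Gamma_1,\dots,\Gamma_n$ in $\Aut(X)$ such that $Y$ and $\bigsqcup_i\Gamma_i\backslash X$ become isomorphic after at most $Cb$ vertices are removed from each. The lattices may have torsion, and two distinct orbits are adjacent in $\Gamma_i\backslash X$ if they contain adjacent vertices.

\begin{thm}\label{thm:main}
There is an absolute constant $Q$ such that the following holds. Let $K$ be a commutative non-archimedean local field with residue field $\F_q$, and assume that $q^{\lfloor d/20\rfloor}\geq Q$. Then $X_d(K)$ is robustly LG-rigid if and only if $K$ has characteristic $0$.
\end{thm}

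This covers every $K$ once $d$ is large, and every $d\geq 20$ once $q$ is large. Our argument does not reach the remaining cases with $d\geq4$.

The problem has a much studied labelled counterpart, in which the graph is given as an approximate covering of a fixed finite complex. That is the question of flexible stability in permutations for a discrete group \cite{CL,GT}, which was recently addressed for $\mathrm{SL}(n,\Z)$ in \cite{SL}. Results of this kind do not apply here, because there is no complex to map to: incommensurable quotients of $X$ do not even have a common finite cover. Theorem \ref{thm:main} is rather a stability theorem for the locally compact group $\Aut(X)$, a type of question raised by Bowen and Burton \cite[Problem 13]{BB}.

Two difficulties are specific to this setting. A ball determines a chart into $X$ only with finite $p$-adic precision, and each change of centre costs a digit, whereas the holes to be repaired can be arbitrarily deep. Moreover, repairs create points with finite isotropy groups, and these groups have to stay bounded. We encode a graph by its charts, in what we call a frame system, and proceed as follows.
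\begin{enumerate}[(i)]
\item The vertices of one type can be rebuilt by majority vote from those of other types, \emph{with no loss of precision} (Proposition \ref{prop:sheets}). The isotropy groups stay bounded because $K$ has characteristic $0$.
\item The rebuilt vertices fit together almost perfectly wherever the original errors are sparse. The other regions can be cut away at a small cost, and this halves the defect (Proposition \ref{prop:half}).
\item After finitely many rounds there is no defect left. By \cite{ST16}, the result comes from type-preserving lattices (Proposition \ref{prop:exact}).
\item The construction has a universal property, which lets us forget the types (\S\ref{sec:graphs}).
\end{enumerate}
Correction by majority vote goes back to \cite{BLR}. The use of expansion in links is in the tradition of Garland \cite{Ga} and of cosystolic expansion \cite{KKL,EK}, which was applied to approximate coverings in \cite{DM}. Attaching a congruence subgroup to each simplex follows Schneider and Stuhler \cite{SS}, although our subgroups differ from theirs.

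Here are two consequences, for $X=X_d(K)$ as in Theorem \ref{thm:main} and $K$ of characteristic $0$. The first uses the arithmeticity theorem of Margulis \cite{Ma}, and the fact that removing $o(n)$ vertices from an expander on $n$ vertices leaves a component of size $n-o(n)$.

\begin{cor}
Let $Y_n$ be finite graphs converging to $X$ in the sense of Benjamini and Schramm. Then, up to $o(|Y_n|)$ vertices, $Y_n$ is a disjoint union of quotients of $X$ by arithmetic lattices. If the $Y_n$ are expanders of bounded degree, a single quotient suffices.
\end{cor}

\begin{cor}
Suppose that $Y$ cannot be matched with a union of quotients of $X$ by removing $\varepsilon|Y|$ vertices on each side. Then among $\lceil C/\varepsilon\rceil$ random vertices of $Y$, one is $R$-bad with probability at least $1/2$.
\end{cor}

\section{Frame systems}

Until \S\ref{sec:charp}, $K$ is a finite extension of $\Q_p$, with ring of integers $\OO$, uniformizer $\pi$ and ramification index $e$. We put $s=e+1$. The vertices of $X=X_d(K)$ are the homothety classes of $\OO$-lattices in $K^d$. Let $\widehat G=\Aut(X)$, with a fixed Haar measure, and let $G$ be its type-preserving subgroup. The elements of $G$ are induced by semilinear maps \cite{Ti}. Since $\Aut(K)$ is finite, $\PGL(d,K)$ is open and of finite index in $\widehat G$.

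We put $g=\lfloor d/20\rfloor$ and $\lambda=q^{-g}$. The letter $C$ denotes \emph{absolute} constants, and $\lambda$ is assumed to be smaller than a suitable absolute constant. The notation $O(\cdot)$ allows a dependence on $X$ and on the level $r$ introduced below.

\subsection{Congruence subgroups}
For lattices $x\subset y\subsetneq\pi^{-1}x$ and $r\geq2$, let $N_r(x,y)$ be the image in $G$ of the group
\[\{1+\pi^r m\;:\;m\in M_d(K),\ mx\subset y\}.\]
The group $N_r(x)=N_r(x,x)$ fixes the ball $B(x,r)$ pointwise. For large $r$ it is the whole pointwise stabilizer of this ball in $\widehat G$. Note that
\[N_r(x)\cup N_r(y)\subset N_r(x,y)\subset N_{r-1}(x)\cap N_{r-1}(y).\]

\begin{lem}\label{lem:N}
\begin{enumerate}[(a)]
\item If $z\subset y,y'$ and $y+y'\subsetneq\pi^{-1}z$, then
\begin{align*}
N_r(z,y)N_r(z,y')&=N_r(z,y+y'),\\
N_r(z,y)\cap N_r(z,y')&=N_r(z,y\cap y').
\end{align*}
\item If $j\geq s$ and $n\in N_j(z)\setminus N_{j+1}(z)$, then $n^p\in N_{j+e}(z)\setminus N_{j+e+1}(z)$. In particular the pro-$p$ group $N_s(z)$ is torsion-free.
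\end{enumerate}
\end{lem}
\begin{proof}
The quotient $N_{r-1}(z)/N_r(z)$ is the additive group of endomorphisms of $\pi^{-1}z/z$ modulo scalars. The subgroup $N_r(z,y)$ corresponds to the endomorphisms with image in $y/z$. No nonzero scalar has its image in $(y+y')/z$, and (a) follows. For (b), write $n=1+\pi^jm$ with $m$ not scalar modulo $\pi$. Then $n^p\equiv1+p\pi^jm$ modulo $\pi^{j+e+1}$.
\end{proof}

\subsection{Random flags}
For $-2\leq i\leq7$, a vertex of type $ig$ is said to have \emph{rank} $i$. We represent it by its unique lattice whose volume is $q^{ig}$ times that of $\OO^d$. We write $x<y$ if $x$ and $y$ are adjacent and $x$ has smaller rank, in which case $x\subset y\subset\pi^{-1}x$. A \emph{flag} is a simplex all of whose vertices have a rank. The group $G$ is transitive on the flags with given ranks. Random flags are always uniform among those with the prescribed ranks and incidences.

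Lattices $y_i>z$ are \emph{independent over $z$} if the subspaces $y_i/z$ are in direct sum. We use two elementary facts without further mention. In dimension at least $18g$, a random subspace meets a given one trivially with probability at least $1-\lambda$, provided that their dimensions add up to at most $12g$. For subspaces of complementary dimensions, this probability exceeds $1/4$.

\begin{lem}\label{lem:sampling}
Fix a nonempty flag $\sigma$, and let $\sigma\sqcup\alpha\sqcup\zeta$ be a random flag containing it. For every function $\varphi$ of $\alpha$ with values in $[0,1]$,
\[\E\,\big|\E[\varphi\mid\zeta]-\E\varphi\big|^2\leq C\lambda\,\E\varphi.\]
\end{lem}
\begin{proof}
We bound the norm of $\varphi\mapsto\E[\varphi\mid\zeta]$ on functions of mean zero. Suppose first that $\alpha$ and $\zeta$ are vertices. Either they are independent random variables, or they form a random nested pair of subspaces of some $\F_q^n$, of dimensions $k$ and $l\geq k+g$. In the second case the square of the norm is the classical eigenvalue (see \cite[\S9.3]{BCN})
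\[q^{l-k}\frac{(q^k-1)(q^{n-l}-1)}{(q^l-1)(q^{n-k}-1)}\leq q^{k-l}\leq\lambda.\]
For general $\alpha$, reveal its vertices one at a time and apply this to each martingale difference, adding to $\sigma$ the vertices already revealed. The norm is then at most $|\alpha|\sqrt\lambda$. The same argument for the adjoint gives $|\alpha||\zeta|\sqrt\lambda$ in general.
\end{proof}

\subsection{Frame systems and their defect}
Fix a \emph{level} $r\geq2s$, and write $N=N_r$. If a group $M$ acts on a set $F$, we denote the set of orbits by $F/M$.

\begin{defn}\label{def:system}
A \emph{frame system} on an interval $I$ of at least three ranks consists of the following data.
\begin{enumerate}[(F1)]
\item A finite set $F(x)$ of \emph{frames} for each $x$ with rank in $I$, and an action of $G$ on their disjoint union with $\gamma F(x)=F(\gamma x)$. The stabilizer in $N_s(x)$ of each frame at $x$ must be exactly $N(x)$.
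\item For $x<y$, a partial bijection $\rho_{xy}$ from $F(x)/N(x,y)$ to $F(y)/N(x,y)$. The family $\rho$ must be $G$-invariant.
\end{enumerate}
Two frames are \emph{related} if their classes correspond under $\rho$. A \emph{morphism} is a $G$-equivariant family of maps $F(x)\to F'(x)$ that sends related frames to related frames.
\end{defn}

If $N(x)\subset M\subset N_s(x)$, we give each point of $F(x)/M$ the \emph{mass} $\mathrm{vol}(M)$. Integrals are taken with respect to mass. By (F1), projections preserve mass. If $N(x,y)\subset M\subset N_s(x)\cap N_s(y)$, then $\rho_{xy}$ induces a mass-preserving partial bijection modulo $M$.

A frame at a vertex of a triangle $x<y<w$ \emph{closes} this triangle if it belongs to a triple of frames at $x,y,w$ that are pairwise related modulo $N(x,w)$. The frames that close it have the same mass at the three vertices. The \emph{defect} of the triangle is the total mass of the frames that do not close it. The defect $\delta(F)$ of the system is the largest defect of a triangle.

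The basic example comes from a \emph{lattice space} $\Omega$, by which we mean a finite disjoint union of spaces $G/\Gamma$ with $\Gamma$ a cocompact lattice. Put $F_\Omega(x)=\Omega/N(x)$, and let $\rho_{xy}$ be the identity of $\Omega/N(x,y)$. By Lemma \ref{lem:N}(b) this is a frame system, and its defect is $0$.

By transitivity, the mass of a set attached equivariantly to a flag depends only on the ranks of the flag. So in an integral over frames we may either fix a flag or average over it. We do this freely when applying Lemma \ref{lem:sampling}.

\subsection{A random walk that detects errors}
Let $\zeta$ be a flag, possibly empty, with ranks outside $I$. Let $a\in F(x)$, where $x$ is adjacent to all of $\zeta$. A step of the walk from $a$ goes as follows. Choose two other ranks in $I$ at random, and then a random triangle with these ranks that contains $x$ and is adjacent to $\zeta$. If $a$ does not close it, the step \emph{fails}. Otherwise move to a random vertex of the triangle, and to a random frame at this vertex that lies in a closing triple with $a$.

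Let $h^n_\zeta(a)$ be the probability that one of the first $n$ steps fails. This function is invariant under the stabilizer of $x$ and $\zeta$. We omit $\zeta$ when it is empty.

\begin{lem}\label{lem:walk}
For $n\leq5$ we have $\int_{F(x)}h^n_\zeta\leq C\delta(F)$ and $\int_{F(x)}|h^n_\zeta-h^n|^2\leq C\lambda\,\delta(F)$.
\end{lem}
\begin{proof}
The first bound holds because each move preserves mass. For a triangle $\tau$, let $\Phi_\zeta(a,\tau)$ be $1$ if $a$ does not close $\tau$, and otherwise the expected value of $h^n_\zeta$ after a move in $\tau$. Then
\[h^{n+1}_\zeta-h^{n+1}=\E[\Phi_\zeta-\Phi\mid\zeta]+\big(\E[\Phi\mid\zeta]-\E\Phi\big).\]
The first term has $L^2$-norm at most $\max_x\|h^n_\zeta-h^n\|_{L^2(F(x))}$. By Lemma \ref{lem:sampling}, the second has squared norm at most $C\lambda\int h^{n+1}$. We conclude by induction on $n$.
\end{proof}

\section{Rebuilding vertices}

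In this section $k\in\{1,2,3\}$, and $F$ is a frame system of defect $\delta$ on the ranks $1,\dots,m$, where $2k+1\leq m\leq 7$. Let $z$ have rank $1-k$. Let $P=P_z$ be the set of $y>z$ of rank $1$, and put $F_z(w)=F(w)/N(z,w)$ for $w>z$ of rank in $[1,m]$.

\begin{prop}\label{prop:sheets}
There are finite sets $\Sh(z)$ of \emph{sheets}, and partial maps $\Sh(z)\to F_z(w)$, $S\mapsto S(w)$, for $w>z$ of rank in $[1,k+1]$, that satisfy (F1) and (F2) and have the following properties. The triangles below are those of the form $z<y<w$ with $y\in P$ and $w$ of rank at most $k+1$.
\begin{enumerate}[(a)]
\item If $a=S(y)$, then $a$ closes a random triangle $z<y<w$ with probability at least $1-Ch^2_z(a)$.
\item There is an absolute $c>0$ such that every $a\in F_z(y)$ with $h^4_z(a)\leq c$ is of the form $S(y)$, where $S$ closes a random triangle with probability at least $1-C(h^4_z(a)+\lambda)$.
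\item Each triangle has defect at most $C\delta$.
\item Every morphism $j\colon F\to F_\Omega$ extends to equivariant maps $\Sh(z)\to F_\Omega(z)$ that preserve relations.
\end{enumerate}
\end{prop}

\subsection{Compatible frames}
Put $A=N_{r-1}(z)$. This group fixes all neighbours of $z$, and the abelian group $A/N(z,y)$ acts freely on $F_z(y)$. For $z<y<w$, the relation $\rho_{yw}$ gives an $A$-equivariant partial map $F_z(y)\to F_z(w)$. It is injective on $A$-orbits, and two frames with the same image differ by an element of $N(z,w)$.

Call $a\in F_z(y)$ and $a'\in F_z(y')$ \emph{compatible} if their images in $F_z(y+y')$ are defined and equal. Lemma \ref{lem:N}(a) gives the following at once.

\begin{lem}\label{lem:det}
\begin{enumerate}[(a)]
\item If $(y+y_1)\cap(y+y_2)=y$, at most one element of $F_z(y)$ is compatible with two given frames at $y_1$ and $y_2$.
\item Two elements of $F_z(y_2)$ that are compatible with the same frame at $y_1$ differ by an element of $N(z,y_1)$.
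\end{enumerate}
\end{lem}

A \emph{cube} is an independent triple $(y_0,y_1,y_2)$ in $P$. Let $t$ be its sum. A frame at $y_0$ \emph{closes} the cube if its image at $t$ is defined and closes the six triangles $y_i<y_i+y_j<t$. In that case there is an $A$-orbit over each of the seven lattices involved, and all the maps between these orbits are defined and commute.

\begin{lem}\label{lem:cube}
Let $a_0\in F_z(y_0)$ and $a_1\in F_z(y_1)$.
\begin{enumerate}[(a)]
\item If $a_0,a_1$ are compatible and $a_0$ closes the cube $(y_0,y_1,y)$, then some $a\in F_z(y)$ is compatible with both.
\item Let $y_0,y_1,y,y'$ be independent, and suppose that $a_i$ closes $(y_i,y,y')$ for $i=0,1$. If $a\in F_z(y)$ and $a'\in F_z(y')$ are each compatible with both $a_0$ and $a_1$, then they are compatible with each other.
\item The frame $a_0$ closes a random cube through $y_0$ with probability at least $1-Ch^2_z(a_0)$.
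\end{enumerate}
\end{lem}
\begin{proof}
(a) Choose $a$ compatible with $a_0$. The images of $a$ and $a_1$ at $y+y_1$ become equal at $t=y_0+y_1+y$. So they differ by an element of $N(z,t)=N(z,y_0)N(z,y+y_1)$, which we may take in $N(z,y_0)$. Modify $a$ by this element.

(b) The images of $a$ and $a'$ at $y+y'$ become equal at $y+y'+y_i$, for $i=0,1$. So they differ by an element of $\bigcap_iN(z,y+y'+y_i)=N(z,y+y')$.

(c) The two triangles through $y_0$ are uniform, so they are tested by the first step of the walk. Given $w=y_0+y_i$, the triangle $y_i<w<t$ is uniform subject to $y_i$ being a complement of $y_0$ in $w$. Its law therefore has density at most $4$, and it is tested by a second step taken from $w$. In the same way, the triangles through $y_1+y_2$ are tested by a second step taken from $t$.
\end{proof}

\subsection{Sheets}
For the rest of this section, frames over lattices that are not independent over $z$ count as incompatible. A \emph{section} is a partial function $f$ on $P$ with $f(y)\in F_z(y)$. Its \emph{error} is the proportion of $(y,y')\in P^2$ for which $f(y),f(y')$ fail to be defined and compatible. A \emph{near-section} is a section with error at most $10^{-4}$. Call $y$ \emph{typical} for $f$ if $f(y)$ is compatible with $99\%$ of the $f(y')$. For a near-section, $99\%$ of $P$ is typical.

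\begin{lem}\label{lem:dichotomy}
Let $f,f'$ be near-sections. If they agree on a tenth of $P$, then they agree on $95\%$ of $P$. If $f'(y)\in Af(y)$ on a tenth of $P$, then there is $n\in A$ such that $f'=nf$ on $95\%$ of $P$.
\end{lem}
\begin{proof}
In the given tenth, choose $y_1,y_2$ that are typical and carry compatible values, both for $f$ and for $f'$. In the second case, Lemma \ref{lem:det}(b) lets us replace $f$ by some $nf$ that agrees with $f'$ at $y_1$ and $y_2$. In both cases, Lemma \ref{lem:det}(a) gives agreement on a proportion $0.96-\lambda$ of $P$.
\end{proof}

So agreeing on a tenth of $P$ is an equivalence relation on near-sections. We define $\Sh(z)$ to be the set of classes. For $y\in P$, we put $S(y)=a$ if there is $f\in S$ such that $a$ is compatible with $3/4$ of the $f(y')$. For $w$ of rank in $[2,k+1]$ we define $S(w)$ in the same way, with $2/3$ in place of $3/4$. Since any two members of $S$ agree on $95\%$ of $P$, Lemma \ref{lem:det}(a) shows that there is at most one such value. Note that $S(y)=f(y)$ when $y$ is typical for $f\in S$. All of this is $G$-equivariant.

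Let us check (F2). If $S(w)=S'(w)$, then representatives of $S$ and $S'$ take values in the same $A$-orbit on a third of $P$. Hence $S'=nS$ for some $n\in A$, and $n\in N(z,w)$ because $n$ fixes $S(w)$. Conversely, $(nS)(w)=S(w)$ for $n\in N(z,w)$.

Let us check (F1). Clearly $N(z)$ acts trivially. If $n\in N_{s+1}(z)$ fixes $S$, then $n$ lies in $N_s(y)$ and fixes $S(y)$ whenever this is defined, so $n\in N(z,y)$. Taking two independent such $y$ gives $n\in N(z)$. Finally, suppose that some $n\in N_s(z)\setminus N_{s+1}(z)$ fixes $S$. Then so does $n^p$, which lies in $N_{s+1}(z)\setminus N(z)$ by Lemma \ref{lem:N}(b), a contradiction. This last step is the one that needs characteristic $0$.

\subsection{Proof of Proposition \ref{prop:sheets}}
(a) Choose $f\in S$ such that $a$ is compatible with $3/4$ of the $f(y')$. Given $w$, and $y'$ independent of $w$, put $t=w+y'$. Consider the triangles
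\[y<w<t,\qquad y<y+y'<t,\qquad y'<y+y'<t.\]
Suppose that they are closed by $a$ and its images, and that $f(y')$ is compatible with $a$. Then $f(y')$ is compatible with the image of $a$ at $w$. So this image is $S(w)$ unless one of the triangles fails for more than $1/20$ of the $y'$. As in Lemma \ref{lem:cube}(c), one of them fails with probability at most $Ch^2_z(a)$ over $(w,y')$. Markov's inequality concludes.

(b) Write $(y_0,a_0)$ for $(y,a)$, and $h=h^4_z(a_0)$. For a random $y_1\in P$, the frames at $y_1$ compatible with $a_0$ lie in the $A$-orbit reached by the two moves $y_0\to y_0+y_1\to y_1$. So such a frame $a_1$ exists with probability at least $1-Ch-\lambda$, and
\begin{equation}\label{eq:twosteps}
\E\big[h^2_z(a_1)\,;\,a_1\text{ exists}\big]\leq Ch.
\end{equation}
Let $f(y)$ be the frame compatible with $a_0$ and $a_1$, when $(y_0,y_1,y)$ is a cube and such a frame exists. By Lemma \ref{lem:cube} and \eqref{eq:twosteps}, there is a choice of $y_1$ for which $f$ has error at most $C(h+\lambda)$. If $c$ and $\lambda$ are small, $f$ is a near-section, and its class $S$ satisfies $S(y_0)=a_0$. Moreover $S(y)=f(y)$ outside a proportion $C(h+\lambda)$ of $P$. All values of $f$ are compatible with $a_0$, so \eqref{eq:twosteps} applies to them, and (a) gives the required bound.

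(c) Let $\bar h(S)$ be the average of $h^2_z(S(y))$ over $P$, where undefined terms count as $0$. We claim that $S(y)$ is undefined with probability at most $C\bar h(S)$.

Fix $f\in S$, and $y$ such that $S(y)$ is undefined. For $90\%$ of the pairs $(y_0,y_1)$, both members are typical, the frames $a_i=f(y_i)=S(y_i)$ are compatible, and $(y_0,y_1,y)$ is a cube. If $a_0$ closes this cube, let $a\in F_z(y)$ be given by Lemma \ref{lem:cube}(a). For $97\%$ of the $y'$, the frame $f(y')$ is compatible with $a_0$ and $a_1$, and $y_0,y_1,y,y'$ are independent. But $a$ is compatible with less than $3/4$ of the $f(y')$. By Lemma \ref{lem:cube}(b), for a fifth of the $y'$ some $a_i$ fails to close $(y_i,y,y')$. So for this $y$, one of the three cubes fails with probability at least $1/6$ over $(y_0,y_1,y')$. Averaging over $y$ and using Lemma \ref{lem:cube}(c) proves the claim.

By the claim, (a) and Lemma \ref{lem:walk}, the sheets that do not close a given triangle have mass at most $C\int\bar h\leq C\delta$. By (b) and Lemma \ref{lem:walk}, the mass of $F(y)$ exceeds that of $\Sh(z)$ by at most $C\delta$, and hence so does the mass of $F(w)$. This bounds the defect at the other two vertices.

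(d) Let $f\in S$, and choose typical $y_1,y_2$ with compatible values. By Lemma \ref{lem:N}(a), $jf(y_1)$ and $jf(y_2)$ are the images of a unique frame in $F_\Omega(z)$, which we call $j(S)$. By Lemma \ref{lem:det}(a), its image is $jf(y)$ for $97\%$ of the $y$. This property characterizes $j(S)$, which is therefore independent of the choices. By the same lemma, its image at $w$ is $j(S(w))$ whenever $S(w)$ is defined. \qed

\section{Removing the defect}

\begin{prop}\label{prop:half}
Let $F$ be a frame system of defect $\delta$ on the ranks $-2,-1,0$. There is a frame system $F^+$ of the same level on these ranks, with $\delta(F^+)\leq\delta/2$, and an injective morphism $\iota$ from an invariant subset $F_0\subset F$ to $F^+$, such that:
\begin{enumerate}[(a)]
\item the complements of $F_0$ and of $\iota(F_0)$ have mass $O(\delta)$ at each vertex;
\item for every morphism $j\colon F\to F_\Omega$, there is a morphism $j^+\colon F^+\to F_\Omega$ with $j^+\iota=j$ on $F_0$.
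\end{enumerate}
\end{prop}

The defect is an integer multiple of $\mathrm{vol}(N(x))$, which does not depend on $x$. So the iteration of Proposition \ref{prop:half} terminates, and summing a geometric series gives the following.

\begin{cor}\label{cor:zero}
Proposition \ref{prop:half} holds with $\delta(F^+)=0$.
\end{cor}

The rest of the section proves Proposition \ref{prop:half}. We first extend $F$ to the ranks $1,\dots,7$, and then rebuild the ranks $-2,-1,0$ from these.

\subsection{Extension to all ranks}
Passing to dual lattices reverses the order and respects the groups $N(x,y)$. So the dual of Proposition \ref{prop:sheets} for $k=1$ turns a system on the ranks $i,i+1,i+2$ into a system on $i+1,i+2,i+3$, and multiplies the defect by at most $C$. Applying it seven times, we get frames in all ranks $-2,\dots,7$, with relations between ranks that differ by at most $2$.

We define the other relations by induction on the difference of ranks. Let $x<y$ have ranks differing by at least $3$. For $x<u<y$, put $\rho^u=\rho_{uy}\rho_{xu}$, taken modulo $N(x,y)$. If $x<u<u'<y$, the triangles $x<u<u'$ and $u<u'<y$ show that $\rho^u$ and $\rho^{u'}$ are defined and equal outside a set of mass $C\delta$. Any two intermediate vertices are joined by at most four such steps, because two subspaces of dimension $g$ lie in one of dimension $2g$. Let $\rho_{xy}$ consist of the pairs that belong to $\rho^u$ for more than half of the $u$. This is a partial bijection, and it agrees with each $\rho^u$ outside a set of mass $C\delta$.

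We have obtained a frame system on the ranks $-2,\dots,7$ with defect at most $C\delta$, which we still call $F$. By Proposition \ref{prop:sheets}(d), morphisms to $F_\Omega$ extend to it.

\subsection{Relations between sheets}
Apply Proposition \ref{prop:sheets} for $k=1,2,3$ to the restriction of $F$ to the ranks $1,\dots,7$. The functions $h$ below refer to this restriction. We get a set $\Sh(z)$ for every $z$ of rank $0$, $-1$ or $-2$.

For two such vertices $z<z'$, put $P_{zz'}=P_z\cap P_{z'}$. Declare $S\in\Sh(z)$ and $S'\in\Sh(z')$ to be \emph{related} if $S(y)\equiv S'(y)$ modulo $N(z,y)$ for more than $2/3$ of the $y\in P_{zz'}$. Two sheets related to the same sheet are congruent modulo $N(z,y)$ for a third of the $y$. Among these $y$ there are two whose intersection is $z'$, so the two sheets are congruent modulo $N(z,z')$, by (F1) and Lemma \ref{lem:N}(a). Thus $\Sh$ is a frame system on the ranks $-2,-1,0$.

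Call a frame $a$ of rank $1$ \emph{quiet} if $h^4(a)\leq\eta$, where $\eta\leq c/2$ is an absolute constant fixed in the next proof. Call a set \emph{negligible} if its mass is at most $C\lambda\delta$. The next lemma is the source of the gain.

\begin{lem}\label{lem:quiet}
Let $z<z'$ and $y\in P_{zz'}$. The quiet frames at $y$ that do not close the triangle $z<z'<y$ form a negligible set.
\end{lem}
\begin{proof}
Let $a$ be quiet. By Lemma \ref{lem:walk}, after excluding a negligible set, both $h^4_z(a)$ and $h^4_{z'}(a)$ are at most $2\eta$. Proposition \ref{prop:sheets}(b) gives $S\in\Sh(z)$ and $S'\in\Sh(z')$ whose values at $y$ are the classes of $a$.

Let $T$ be either of these sheets. Consider the flags $y_1<w$ in which $y_1$ has rank $1$, and $w$ has the rank of a sum of two elements of $P_{zz'}$ independent over $z'$. Let $\varphi_T(y_1,w)$ be $1$ if $T$ does not close the triangle formed by its vertex, $y_1$ and $w$, and $0$ otherwise. We average $\varphi_T$ in three ways, always over flags adjacent to both $z$ and $z'$:
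\begin{enumerate}[(1)]
\item the flag $y_1<w$ is random;
\item $y_1=y$, and $w$ is random;
\item $w>y$ is random, and then $y_1<w$ is random.
\end{enumerate}
We have $\int\E\varphi_T\leq C\delta$ by Proposition \ref{prop:sheets}(c). So Lemma \ref{lem:sampling} and Chebyshev's inequality give the following outside a negligible set of $T$, and hence of $a$. The average (1) is within $\eta$ of the failure probability bounded in Proposition \ref{prop:sheets}(b). The average (2) is within $\eta$ of the one bounded in Proposition \ref{prop:sheets}(a). The average (3) is within $\eta$ of (1); here the lemma is applied with $\sigma=\{z,z'\}$, $\alpha=\{w\}$ and $\zeta=\{y\}$. All three averages are therefore at most $C(\eta+\lambda)$, with $C$ independent of $\eta$.

Call $y_1,y_2\in P_{zz'}$ \emph{coherent} if they are independent over $z'$, and $\varphi_S$ and $\varphi_{S'}$ vanish at $(y_i,y_1+y_2)$ for $i=1,2$. On a coherent pair, each of $S$ and $S'$ takes values that are compatible as elements of $F_z$. Fix $\eta$ small enough. Then by (1), $99\%$ of all pairs are coherent. By (2) and (3), $y$ is coherent with $99\%$ of $P_{zz'}$.

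Choose $y_2$ coherent with $y$ and with $90\%$ of $P_{zz'}$. By Lemma \ref{lem:det}(b), there is $n\in N(z,y)$ such that $S$ and $nS'$ have the same values in $F_z(y)$ and in $F_z(y_2)$. By Lemma \ref{lem:det}(a), they have the same value in $F_z(y_3)$ whenever $y_3$ is coherent with $y$ and $y_2$ and the three are independent over $z'$. This holds for more than $2/3$ of the $y_3$. So $S$ is related to $nS'$, and $a$ closes the triangle.
\end{proof}

\subsection{The cut}
For $S\in\Sh(z)$, let $\kappa(S)$ be the proportion of $y\in P_z$ for which $S(y)$ is defined and quiet. If $S$ lies over one of the vertices $z<z'$, let $\kappa_{zz'}(S)$ be the same proportion in $P_{zz'}$. By Proposition \ref{prop:sheets}(c) and Lemmas \ref{lem:walk} and \ref{lem:sampling},
\begin{equation}\label{eq:kappa}
\int(1-\kappa)\leq C\delta,\qquad\int|\kappa-\kappa_{zz'}|^2\leq C\lambda\delta.
\end{equation}
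Let $\beta(S)$ be the proportion of $y\in P_{zz'}$ for which $S(y)$ is quiet but does not close $z<z'<y$. Lemma \ref{lem:quiet} says that $\int\beta\leq C\lambda\delta$.

If $S$ is related to no sheet over the other vertex, then $\kappa_{zz'}(S)\leq\beta(S)$. So those unrelated sheets that have $\kappa\geq1/2$ form a negligible set. If $S$ and $S'$ are related, then $|\kappa_{zz'}(S)-\kappa_{zz'}(S')|\leq\beta(S)+\beta(S')$. Integrating over related pairs, we get
\[\int|\kappa(S)-\kappa(S')|^2\leq C\lambda\delta.\]

Choose $\theta$ uniformly in $[1/2,3/4]$. It separates $\kappa(S)$ from $\kappa(S')$ with probability at most $4|\kappa(S)-\kappa(S')|$. This can only happen if one of the two values is at most $3/4$, which by \eqref{eq:kappa} confines the pair to a set of mass $C\delta$. By the Cauchy-Schwarz inequality, we can fix $\theta$ so that the related pairs it separates have mass at most $C\sqrt\lambda\,\delta$, for all three pairs of ranks. Define
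\[F^+=\{S\in\Sh\;:\;\kappa(S)\geq\theta\}.\]
By the above, the masses of $F^+$ in the three ranks differ by at most $C\sqrt\lambda\,\delta$.

Now consider a triangle $z<z'<z''$ and $S\in F^+(z)$. By \eqref{eq:kappa} and Lemma \ref{lem:quiet}, outside a negligible set of $S$, the following holds for a third of the $y\in P_{zz''}$: the frame $S(y)$ closes the three triangles formed by $y$ and two of $z,z',z''$. For each such $y$ we have $\rho_{z'z''}\rho_{zz'}S\equiv\rho_{zz''}S$ modulo $N(z,y)$. Two of these $y$ have intersection $z''$, so the congruence holds modulo $N(z,z'')$. In other words, $S$ closes the triangle in $\Sh$. After excluding a further mass $C\sqrt\lambda\,\delta$, it closes it in $F^+$. Comparing masses at $z'$ and $z''$, we conclude that
\[\delta(F^+)\leq C\sqrt\lambda\,\delta\leq\delta/2.\]
This is the last condition on $\lambda$, and it fixes the constant $Q$.

\subsection{Comparison of $F$ and $F^+$}
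Let $F_0(z)$ consist of the $a\in F(z)$ from which the walk in the extended system, on all ten ranks, cannot fail within five steps. A nonzero failure probability is bounded below in terms of $X$. So the complement of $F_0(z)$ has mass $O(\delta)$, by Lemma \ref{lem:walk}.

For $a\in F_0(z)$, the section $y\mapsto\rho_{zy}a$ is compatible on all independent pairs, and all its values are quiet. Its class $\iota(a)$ therefore lies in $F^+(z)$. The map $\iota$ is injective by Lemma \ref{lem:N}(a). It preserves relations because $a$ closes all triangles $z<z'<y$. The masses of $F$ and $F^+$ differ by at most $C\delta$, by Proposition \ref{prop:sheets}(c) and \eqref{eq:kappa}. This proves (a).

For (b), extend $j$ to all ranks, and let $j^+$ be given by Proposition \ref{prop:sheets}(d). If $S$ and $S'$ are related, then $j^+S\equiv j^+S'$ modulo $N(z,y)$ for two lattices $y$ with intersection $z'$, so these frames are related. Finally, $j^+\iota(a)$ and $j(a)$ have the same image at every $y\in P_z$, so they are equal. \qed

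\section{Proof of Theorem \ref{thm:main}}

\subsection{Systems without defect}
Let $\Delta\subset X$ be the subcomplex spanned by the ranks $-2,-1,0$. It is connected and simply connected \cite{Bj}, and $G$ acts cocompactly on it. A system of level $r$ can be \emph{reduced} to a lower level $\ell$, by replacing $F(x)$ with $F(x)/N_\ell(x)$.

We use two known facts. First, a simply connected simplicial complex whose balls of large enough radius are those of $X$ is isomorphic to $X$ \cite[\S3]{ST16}. Second, for every $\ell$ there is $R$ such that an isomorphism between balls of radius $R$ in $X$ agrees with an automorphism of $X$ on the concentric ball of radius $\ell$ \cite[Lemma 4.1]{ST19}.

\begin{prop}\label{prop:exact}
Let $\ell$ be large, and let $r$ be large in terms of $\ell$. Let $F$ be a frame system of level $r$ and defect $0$ on the ranks $-2,-1,0$. Then its reduction to level $\ell$ is isomorphic to $F_\Omega$ for some lattice space $\Omega$. Moreover, the reduction of any morphism $F\to F_{\Omega'}$ is induced by a $G$-map $\Omega\to\Omega'$.
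\end{prop}
\begin{proof}
Near any vertex $v\in X$, the vertices of $\Delta$ can be joined, and the resulting loops contracted, within a bounded part of $\Delta$. So there is $r'<r$, with $r-r'$ depending only on $X$, such that the relations canonically identify all the sets $F(x)/N_{r'}(v)$ for $x\in\Delta\cap B(v,2)$. Call this set $E(v)$. For a simplex $\sigma$ of $X$, let $M_\sigma$ be the group generated by the $N_{r'}(v)$ for $v\in\sigma$. Then $E(\sigma)=E(v)/M_\sigma$ is canonically independent of $v\in\sigma$.

Consider the category whose objects are the pairs $(\sigma,a)$ with $a\in E(\sigma)$. A morphism $(\sigma,a)\to(\tau,a')$ is a coset $M_\tau\gamma$, with $\gamma\in G$, such that $\gamma\sigma\subset\tau$ and $\gamma a$ projects to $a'$. If $\sigma\subset\tau$, then $M_\tau/M_\sigma$ acts freely on $E(\sigma)$, by (F1). So when $a$ projects to $a'$, the automorphism group of $(\tau,a')$ is identified with the stabilizer of $\tau$ in that of $(\sigma,a)$. This category therefore describes a finite complex of finite groups, whose local development at $(\sigma,a)$ is the star of $\sigma$ in $X$.

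This complex of groups is non-positively curved, and hence developable \cite[III.$\mathcal C$.4.17]{BH}. Thus $E=\bigsqcup_i\widetilde E_i/\Gamma_i$, where the universal covers $\widetilde E_i$ are infinite systems of the same kind on which the groups $G_\sigma/M_\sigma$ act freely. Each $X_i=\widetilde E_i/G$ is a CAT(0) simplicial complex, and $\Gamma_i$ acts on it properly and cocompactly.

A frame in $\widetilde E_i(v)$ can be transported, modulo $N_{\lfloor r'/2\rfloor}(v)$, over a convex ball around $v$ whose radius tends to infinity with $r$. This gives a type-preserving local isometry from the ball to $X_i$. It is an isometry onto a ball, because both spaces are CAT(0). By the first fact, $X_i\simeq X$, and we may choose the isomorphism to preserve types. The stabilizers in $\Gamma_i$ act faithfully on these balls by (F1), so $\Gamma_i$ is a cocompact lattice in $G$.

Put $\Omega=\bigsqcup_iG/\Gamma_i$. By the second fact, the isometries above are restrictions of elements of $G$ on $B(v,\ell')$, where $\ell'$ tends to infinity with $r$. This defines equivariant maps $E(v)/N_{\ell'}(v)\to\Omega/N_{\ell'}(v)$ that preserve relations. They are bijective, because they match orbits and stabilizers.

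Now let $j\colon F\to F_{\Omega'}$ be a morphism, reduced to level $\ell'$, and let $\omega\in\Omega$. The frames of $\omega$ are sent to frames $N_{\ell'}(x)\gamma_x\Gamma'$ of a single component $G/\Gamma'$. For $x<y$ there is $\gamma_{xy}\in\Gamma'$ with $\gamma_y\in N_{\ell'}(x,y)\gamma_x\gamma_{xy}$. Since $N_s(x)$ is torsion-free, the $\gamma_{xy}$ are unique and form a cocycle on $\Delta$. So we can choose the $\gamma_x$ to make them all trivial. The maps $\gamma_x^{-1}$ then agree on large overlapping balls. They glue to a covering $X\to X$, that is, to an element $\gamma^{-1}\in G$. If $\ell'$ is large enough, $\gamma\in N_\ell(x)\gamma_x$ for all $x$. The required $G$-map is $\omega\mapsto\gamma\Gamma'$.
\end{proof}

\subsection{From graphs to lattices}\label{sec:graphs}
Let $r$ be large, let $R$ be large in terms of $r$, and let $Y$ be a finite graph with $b$ vertices that are $R$-bad. Several steps below lower the level, in a way that does not depend on $Y$. We take $r$ so large that the last level is still large.

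A \emph{chart} at $v\in X$ is a rooted isomorphism from $B(v,R)$ onto a ball of $Y$. A \emph{frame of $Y$} of level $\ell\leq r+1$ at $v$ is the restriction of a chart to $B(v,\ell)$. The group $\widehat G$ acts on frames. By the second fact above, the frames at $v$ form one free orbit of $\widehat G_v/N_\ell(v)$ for each good vertex of $Y$.

A frame of level $\ell$ restricts to a frame of level $\ell-1$ at each neighbour of $v$ whose image is good. For $x<y$ in $\Delta$, we relate the restrictions to $x$ and $y$ of each frame of level $r+1$ at $x$. This defines a frame system of level $r$. Its defect is $O(b)$, because a frame whose centre has only good neighbours closes every triangle.

A lattice space also has frames $\Omega/N_\ell(v)$ and restriction maps at all vertices of $X$. An \emph{almost isomorphism} from $Y$ to $\Omega$ is a $G$-equivariant injective partial map between their frames of some large level, over all vertices of $X$, that commutes with restriction and whose domain and image have complements of mass $O(b)$.

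\begin{lem}\label{lem:almost}
There is an almost isomorphism from $Y$ to a lattice space. Moreover, given a bounded number of almost isomorphisms $\iota_i$ from $Y$ to $\Omega_i$, there is one of lower level, $\iota'$ from $Y$ to some $\Omega'$, together with $G$-maps $\Phi_i\colon\Omega'\to\Omega_i$, such that $\Phi_i\iota'=\iota_i$ outside a set of mass $O(b)$.
\end{lem}
\begin{proof}
Corollary \ref{cor:zero} and Proposition \ref{prop:exact} give such a map $\iota$ over $\Delta$. Given a frame at any $v\in X$, extend it to a chart, restrict this chart to a nearby $x\in\Delta$, apply $\iota$, and restrict back to $v$. Two choices of $x$ are joined by a path of bounded length in $\Delta$. Outside a set of mass $O(b)$, the map $\iota$ is defined all along these paths. So at a lower level the result does not depend on any choice, and we obtain an almost isomorphism.

One level lower, the $\iota_i$ are morphisms on their common domain over $\Delta$. Run the same construction starting from this domain, and use Proposition \ref{prop:half}(b) and the last assertion of Proposition \ref{prop:exact}.
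\end{proof}

It remains to pass from $G$ to $\widehat G$. Let $\iota$ be an almost isomorphism from $Y$ to $\Omega$. Let $\widehat\Omega$ be the space of $G$-maps $\widehat G\to\Omega$, on which $\widehat G$ acts by right translation. As a $G$-space, $\widehat\Omega=\prod_\gamma\Omega^\gamma$, where $\gamma$ runs over representatives of $G\backslash\widehat G$ and $\Omega^\gamma$ is $\Omega$ with the action twisted by $\gamma$. Each $\iota^\gamma(a)=\iota(\gamma a)$ is an almost isomorphism to $\Omega^\gamma$. Apply Lemma \ref{lem:almost} to these, obtaining $\Omega'$, $\iota'$ and maps $\Phi_\gamma$ at some level $\ell$. The partial map
\[J=(\iota^\gamma)_\gamma,\qquad\text{with values in }\prod_\gamma\big(\Omega^\gamma/N_\ell(v)\big),\]
is injective and $\widehat G$-equivariant.

Call a $G$-orbit in $\widehat\Omega$ \emph{diagonal} if it projects injectively to every factor. The frames of a diagonal orbit embed in the target of $J$. We claim that distinct diagonal orbits have disjoint images there. Suppose that they contain points $(\omega_\gamma)$ and $(n_\gamma\omega_\gamma)$ with $n_\gamma\in N_\ell(v)$, where we may assume that $n_1=1$. Then all these coordinates have the same stabilizer $\Gamma$, so each $n_\gamma$ normalizes $\Gamma$. The lattice $\Gamma$ is finitely generated and has trivial centralizer, so its normalizer is discrete. As $N_\ell(v)$ is compact and torsion-free, $n_\gamma=1$, which proves the claim.

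Let $\Omega^*$ be the union of the diagonal orbits for which, at every vertex, more than half of the frames are values of $J$. This is a $\widehat G$-invariant finite union of orbits. Hence $\Omega^*=\bigsqcup_i\widehat G/\Gamma_i$ for some cocompact lattices $\Gamma_i<\widehat G$.

Outside a total mass $O(b)$, each orbit of $\Omega'$ has the following property: at every vertex, more than half of its frames are of the form $\iota'(a)$, with $\Phi_\gamma\iota'(a)=\iota^\gamma(a)$ for all $\gamma$. On such an orbit the coverings $\Phi_\gamma$ have degree $1$, because the $\iota^\gamma$ are injective. So $(\Phi_\gamma)_\gamma$ maps it isomorphically onto an orbit of $\Omega^*$. These orbits account for all the frames of $Y$ up to mass $O(b)$, and $J$ covers them up to mass $O(b)$. By the definition of $\Omega^*$, its other orbits then have total mass $O(b)$. Therefore $J$ is a $\widehat G$-equivariant almost isomorphism from $Y$ to $\Omega^*$.

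The $\widehat G$-orbits of frames of $Y$ are its good vertices. Those of $\Omega^*$ are the vertices of $Y^*=\bigsqcup_i\Gamma_i\backslash X$, and each has mass at least $\mathrm{vol}(N_s(v))$. So $J$ induces a bijection between $Y$ and $Y^*$, up to $O(b)$ vertices on each side. It sends edges to edges, because it commutes with restriction. Keep only the good vertices all of whose neighbours lie in its domain; this removes $O(b)$ more. Degrees in $Y^*$ are at most the degree of $X$, so the images of these vertices have no further neighbours, and the induced subgraphs are isomorphic. Hence $X$ is robustly LG-rigid.

\subsection{Positive characteristic}\label{sec:charp}
This direction is essentially contained in \cite{ST16}. Let $K$ have characteristic $p$, and let $R\geq2$. By \cite{ST16}, there is a finite extension $K'$ of $\Q_p$ such that $X_d(K')$ has the same balls of radius $R$ as $X_d(K)$ but is not isomorphic to it. The group $\PGL(d,K')$ has a cocompact lattice \cite{BoH}, which is residually finite. So $X_d(K')$ covers a finite connected graph $Y$ with no $R$-bad vertex, injectively on balls of radius $R$. If $Y$ were also a quotient of $X_d(K)$, counting neighbours and triangles would show that the quotient map is a covering of simplicial complexes. This would give $X_d(K)\simeq X_d(K')$, a contradiction. \qed

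\end{document}
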